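\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\per}{^{\rm per}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ent}{ent}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{The Infinite Riesz Gas\\ Equilibrium Equations for All Long Range Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the classical Riesz gas in $\R^d$ at any positive temperature, for any exponent $-2<s<d$.

We prove that every thermodynamic limit of the periodic gas, and every minimizer of the free energy per unit volume, has a well defined renormalized potential and solves the Dobrushin--Lanford--Ruelle equations. This includes the whole sub-Coulombic range $s<d-2$. These states are number-rigid if and only if $s\leq0$.

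For $0<s<d$ we also treat general domains, and we show that the equations characterize the minimizers of the free energy.
\end{abstract}

\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

A Riesz gas is a system of identical classical particles in $\R^d$, immersed in a uniform neutralizing background, which repel each other through the potential
$$g(x)=\frac{1}{s|x|^{s}}\quad(s\neq0),\qquad g(x)=-\log|x|\quad(s=0).$$
The value $s=d-2$ gives the Coulomb gas. For $s>d$ the infinite gas is well understood \cite{Ruelle,Georgii}. It is a random configuration $X$ solving the Dobrushin--Lanford--Ruelle (DLR) equations: the particles of any bounded region are in thermal equilibrium in the potential of all the others. For $-2<s<d$ this potential is formally
\begin{equation}
\Phi(x)=\sum_{y\in X}g(x-y)-\int_{\R^d}g(x-y)\,dy,
\label{formal}
\end{equation}
a difference of two infinite quantities, and one meets two obstacles.

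\medskip

The first is that the energy does not control \eqref{formal}. A density wave of wavelength $r$ and amplitude $r^{-(d-s)/2}$ has a bounded energy per unit volume, but exerts a force of order $r^{(d-s-2)/2}$. Below the Coulomb exponent, an energy bound is therefore compatible with huge forces coming from remote particles.

The second is the boundary. A layer of charge on the surface of a domain of size $L$ can create a force of order $L^{d-2-s}$ in the bulk. It is thus not clear that different containers lead to the same equations.

\medskip

In his review \cite{Lewin}, Lewin singles out the existence of the infinite Riesz gas, and its characterization by an equilibrium equation, as probably the most important open question of the subject. The one-dimensional Coulomb gas was solved in \cite{Kunz,AM}. DLR equations were obtained for $d=1$, $s=0$ by Dereudre, Hardy, Lebl\'e and Ma\"{\i}da \cite{DHLM}, for $d-1<s<d$ by Dereudre and Vasseur \cite{DV}, and for $\max(0,d-2)<s<d$ in \cite{Lewin}. The Coulomb case was studied by Thoma \cite{Thoma} and, for $d=2$, by Lebl\'e \cite{Leble}. Recently Pei \cite{Pei} treated $d=1$, $-1<s<0$. All these works assume $s\geq d-2$, and we have found no derivation of the DLR equations for $s<d-2$ in the literature.

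Two related questions have also been answered only in part. One is \emph{number-rigidity} \cite{GP}: does the configuration outside a bounded set determine the number of particles inside? The answer is yes for $s=0$ and $d\leq2$ \cite{DHLM,Thoma,Leble}, and for $d=1$, $s\leq-1$ \cite{AM,DD}. Non-rigid states with $s\geq d-2$ appear in \cite{DV,Lewin,Thoma}. The other question is the \emph{variational principle}. Lebl\'e and Serfaty \cite{LS} showed, for logarithmic and Riesz gases with $s\geq d-2$, that the microscopic state minimizes a free energy. One would like to know that minimizing this free energy is the same as solving the DLR equations. For $d=1$, $s=0$ both problems have a unique solution; see the account in \cite{BL}.

\bigskip

We prove the following, in every dimension and at every positive temperature.
\begin{itemize}
\item For all $-2<s<d$, every limit of the periodic gas solves the DLR equations, with a potential given by an explicit summation of \eqref{formal}. So does every minimizer of the free energy.
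\item These states are number-rigid if and only if $s\leq0$.
\item For $0<s<d$, the equations also hold for the bulk limits in arbitrary van Hove domains, and their stationary solutions of finite energy are exactly the minimizers.
\end{itemize}
The last equivalence seems to be new even for the three-dimensional Coulomb gas. We do not prove the third item for $s\leq0$. Nor do we claim uniqueness, since phase transitions are expected.

\medskip

Part of our argument resembles the scheme by which Hainzl, Lewin and Solovej \cite{HLS} obtained the limit of the free energy of quantum Coulomb systems. One first solves the problem in a single reference geometry. One then bounds the free energy of an arbitrary system from below by sliding a tiling over it, following Conlon, Lieb and Yau \cite{CLY} and Graf and Schenker \cite{GS}. Once the total is known to be optimal, each contribution to the lower bound must be optimal too. In \cite{HLS} this carries a \emph{number} from the simplex to other domains. We carry an \emph{equation} from the torus to other states. For $s>0$ we follow \cite{HLS} in averaging over rotated tiles and, in Theorem \ref{thm_dom}, in applying the lower bound to a complement. Our particles being classical, ordinary subadditivity of the entropy will suffice.

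The torus is a good reference because all its points are equivalent. If $\lambda(x)\propto e^{-\beta\Phi(x)}$ is the conditional density of one particle given the others, then $\E\lambda(x)=1$ for all $x$. This bounds $\Phi$ from below, while the positivity of $\hat g$ bounds it from above in the mean. For $s>0$ we obtain an $L^1$ bound on $\Phi$, uniform in the volume. For $s\leq0$ we obtain a bound on its increments, and we complete it by showing that the mean force on a large cloud of particles vanishes. This removes the first obstacle.

The sliding argument removes the second. It shows that every minimizer is a limit of periodic Gibbs states with a vanishing perturbation, and that the bulk limit in a general domain is a minimizer.

\medskip

Section \ref{sec:results} contains the definitions and statements, first for periodic systems and then in general. Section \ref{sec:proofs} contains the proofs.

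\section{Equilibrium States of the Riesz Gas}\label{sec:results}
\subsection{Definitions}

We fix $d\geq1$, $-2<s<d$ and $\beta>0$, and we put $\alpha=d-s\in(0,d+2)$. By scaling, the background has density one. We write $C_\ell=[-\ell/2,\ell/2)^d$, and $B_r$ for the closed ball of radius $r$. With $\hat f(k)=\int f(x)e^{-ik\cdot x}dx$, we have $\hat g(k)=c|k|^{-\alpha}$ away from the origin, where $c>0$.

\subsubsection*{Configurations}
A configuration $X$ is a family of points, identified with its counting measure, such that $(1+|x|)^{-d-1}X$ is a finite measure. The topology is that of weak convergence of these finite measures. Laws whose mean measure is at most $C\,dx$ then form a tight family. We write $X_\Lambda=X\cap\Lambda$, $\tau_uX=\{x-u: x\in X\}$, and $X-1$ for the signed measure $X-dx$.

We shall use a standard fact. Under a stationary law, a translation invariant function coincides almost surely with a \emph{tail function}, that is, one which is unaffected by changes of $X$ in bounded sets. Indeed it can be approximated by local functions, which can then be translated far away.

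\subsubsection*{The free energy}
We use the Ewald decomposition $g=v+w$, where
$$v(x)=c_s\int_1^\infty e^{-t|x|^2}t^{\frac s2-1}dt,\qquad \hat w(k)=c_s\pi^{\frac d2}\int_0^1e^{-\frac{|k|^2}{4t}}t^{-\frac\alpha2-1}dt\quad(k\neq0),$$
and $c_s^{-1}=2\Gamma(1+s/2)$. The function $v$ is positive, integrable and rapidly decreasing, and $w$ is smooth. The function $\hat w$ is positive, rapidly decreasing, and of order $|k|^{-\alpha}$ near the origin. We set $\hat w(0)=+\infty$.

A stationary law $P$ with $\E X(C_1)^2<\infty$ has a spectral measure $S=S_P$, defined by $\E|f*(X-1)(0)|^2=\int|\hat f|^2dS$ for Schwartz functions $f$. Its energy per unit volume is, up to an additive constant,
\begin{equation}
W(P)=\frac12\,\E\sum_{x\in X\cap C_1}\ \sum_{y\in X\setminus x}v(x-y)+\frac12\int\hat w\,dS .
\label{def_W}
\end{equation}
We put $W(P)=+\infty$ if the second moment is infinite. If $W(P)<\infty$ then $S(\{0\})=0$, so $P$ has intensity one.

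Let $\Ent_\Lambda(P)$ be the relative entropy of the law of $X_\Lambda$ with respect to the Poisson process $\Pi_\Lambda$ of intensity one. It is nonnegative, convex and lower semi-continuous in $P$, and superadditive in $\Lambda$. Hence, for stationary $P$ and for cubes $T$ of any orientation, $\Ent_T(P)/|T|$ converges to its supremum $\ent(P)$ as $|T|\to\infty$. The free energy is
$$F(P)=\beta W(P)+\ent(P).$$

\subsubsection*{The renormalized potential}
Fix a radial Schwartz function $\theta$ with $0\leq\hat\theta\leq1$, $\hat\theta=1$ on $B_1$ and $\hat\theta=0$ outside $B_2$. Let $\theta_r=r^{-d}\theta(\cdot/r)$, and
$$g_r=g-\theta_r*g,\qquad \Phi_r(x,X)=\sum_{y\in X}g_r(x-y).$$
Since $\hat g_r=(1-\hat\theta(r\cdot))\hat g$, the function $g_r$ decreases rapidly at infinity and has integral zero. Moreover $g_r-g_1$ is a Schwartz function, and we always read $\Phi_r-\Phi_1$ as the smooth function $(g_r-g_1)*X$. The sum $\Phi_r$ is \eqref{formal} with the background replaced by $\theta_r*X$, which tends to $1$ as $r\to\infty$ when $W(P)<\infty$. We set $c_r(X)=0$ if $s>0$, and $c_r(X)=(g_r-g_1)*X(0)$ if $s\leq0$.

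\begin{definition}[Renormalized potential]
A stationary law $P$ \emph{has a renormalized potential} if $\Phi_r-\Phi_1-c_r$ converges as $r\to\infty$ for the uniform norm on every ball, in $L^1(P)$ when $s>0$, and in probability when $s\leq0$. We then write $\Phi=\lim_{r\to\infty}(\Phi_r-c_r)$.
\end{definition}

We fix a sequence of radii along which the convergence is almost sure, and define $\Phi$ wherever this sequence converges. The gradient of $\theta_r*g$ tends to zero locally uniformly, and so does $\theta_r*g$ itself when $s>0$. The set of convergence is therefore stable under translations and finite modifications, and
\begin{equation}
\Phi(x,X\cup y)=\Phi(x,X)+g(x-y)+b(y),
\label{add}
\end{equation}
where $b$ does not depend on $x$ and vanishes when $s>0$. We introduce
\begin{equation}
\cB(x_1,\dots,x_m|Y)=\exp\Big(-\beta\sum_{i<j}g(x_i-x_j)-\beta\sum_i\Phi(x_i,Y)\Big).
\label{def_B}
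\end{equation}

\begin{definition}[Equilibrium states]
An \emph{equilibrium state} is a stationary law $P$ with $W(P)<\infty$ which has a renormalized potential and satisfies the following DLR equations, for all bounded Borel sets $\Lambda$.
\begin{itemize}
\item Case $s\leq0$. Given $X_{\Lambda^c}$ and $m=X(\Lambda)$, the points in $\Lambda$ have a density proportional to $\cB(\cdot|X_{\Lambda^c})$ on $\Lambda^m$.
\item Case $s>0$. Given $X_{\Lambda^c}$, the law of $X_\Lambda$ has a density proportional to $z^m\cB(x_1,\dots,x_m|X_{\Lambda^c})$ with respect to $\Pi_\Lambda$. The activity $z=z(X)\in(0,\infty)$ is a translation invariant tail function which does not depend on $\Lambda$.
\end{itemize}
\end{definition}

By further conditioning, it is enough to check these equations for balls. The activity is constant when $P$ is ergodic. For $s>0$ the equations are equivalent \cite{NZ} to
\begin{equation}
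\E\sum_{x\in X}f(x,X\setminus x)=\int_{\R^d}\E\Big[z(X)e^{-\beta\Phi(x,X)}f(x,X)\Big]dx\qquad\text{for all }f\geq0.
\label{GNZ}
\end{equation}
One implication is Mecke's formula for $\Pi_\Lambda$. The other follows by applying \eqref{GNZ} $m$ times on the event $X(\Lambda)=m$ and using \eqref{add}.

\begin{remark}\rm
For $s>0$ one may equally cut \eqref{formal} in space. Let $\chi\in C_c^\infty$ equal $1$ near the origin. Then $f=g\chi-g_1$ is a Schwartz function, and $\hat K=\hat f/\hat g$ defines an integrable function of integral zero. In an equilibrium state $r^{-s}f(\cdot/r)*(X-1)=r^{-d}K(\cdot/r)*\Phi$, as one sees by letting $t\to\infty$ in the corresponding identity for $\Phi_t$. This tends to zero by the ergodic theorem. Hence, in $L^1(P)$,
$$\Phi(x,X)=\lim_{r\to\infty}\int g(x-y)\,\chi\Big(\frac{x-y}r\Big)\,d(X-1)(y).$$
\end{remark}

\subsection{Equilibrium equations for periodic systems}

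We identify $N$ points $x_1,\dots,x_N$ of the torus $C_L$ with the periodic configuration $X$ that they generate, and we write $f\per=\sum_{j\in\Z^d}f(\cdot+Lj)$. The \emph{periodic Riesz gas} consists of $N=L^d$ points with a density proportional to
$$\exp\Big(-\beta\sum_{i<j}g^{(L)}(x_i-x_j)\Big),\qquad g^{(L)}(x)=L^{-d}\sum_{k\in(2\pi/L)\Z^d\setminus\{0\}}\hat g(k)e^{ik\cdot x}.$$

We need a slightly larger class of reference systems. For $R\geq1$ define a Schwartz function $w_R$ by
$$\hat w_R(k)=\big(1-\hat\theta(Rk)\big)\hat w(k)+c_0R^\alpha\hat\theta(Rk),$$
where $c_0>0$ is so small that $\hat w_R\leq\hat w$ for all $R$. Let $W_R$ be \eqref{def_W} with $w_R$ in place of $w$. For $R\leq L$, let
$$H_{L,R}(X)=\frac12\sum_{x\in X\cap C_L}\ \sum_{y\in X\setminus x}v(x-y)+\frac12\int_{C_L}w_R*(X-1)\,d(X-1)\ \geq0 .$$
A translation invariant law on the torus satisfies $\E H_{L,R}=L^dW_R$. Up to a function of $N$, we have $H_{L,R}=\sum_{i<j}(v+w_R)\per(x_i-x_j)$. When $R=L$ this pair potential is $g^{(L)}$ plus a constant.

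We consider laws $P_n$ on tori $C_{L_n}$, with $L_n\geq R_n\to\infty$, such that the following hold.
\begin{description}
\item[(A1)] {\it (Gibbs form).} The density of $P_n$ with respect to $\Pi_{C_{L_n}}$ is
$$p_n=m_n(N)\exp(-\beta H_{L_n,R_n}-U_n),$$
where $m_n\geq0$ is any function of the number of particles.
\item[(A2)] {\it (Small perturbation).} $U_n$ is translation invariant and $C^1$ in the positions. For some $\eps_n\to0$,
$$|U_n(X\cup x)-U_n(X)|+|\nabla_xU_n(X\cup x)|\leq\eps_n .$$
\item[(A3)] {\it (Bounded energy).} $\sup_nW_{R_n}(P_n)<\infty$.
\end{description}

\begin{thm}[Equilibrium equations for periodic systems]\label{thm_per}
Let $d\geq1$, $-2<s<d$ and $\beta>0$. Any sequence satisfying \textnormal{\textbf{(A1)}--\textbf{(A3)}} is tight, and all its limit points are equilibrium states. This applies to the periodic Riesz gas as $N\to\infty$. In particular, equilibrium states exist.
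\end{thm}

The difference between the two forms of the DLR equations reflects a real transition at $s=0$.

\begin{thm}[Rigidity threshold]\label{thm_rigid}
Let $P$ be an equilibrium state and $\Lambda$ a bounded Borel set of positive measure. If $s\leq0$, then $X(\Lambda)$ is almost surely a function of $X_{\Lambda^c}$. If $s>0$, then given $X_{\Lambda^c}$ every value of $X(\Lambda)$ has positive probability.
\end{thm}

\subsection{Variational principle and general domains}

The next result involves no boundary condition at all.

\begin{thm}[Variational principle]\label{thm_var}
For all $-2<s<d$ the free energy $F$ has a finite minimum, and every minimizer is an equilibrium state. Conversely, if $0<s<d$, every equilibrium state minimizes $F$.
\end{thm}

\begin{remark}\rm
Neither $F$ nor the periodic gas involves $\theta$. Their minimizers and limits are therefore equilibrium states for every choice of $\theta$. Up to an additive constant, $\Phi$ is the same for all choices, since it can be read off the conditional laws.
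\end{remark}

Bounded Borel sets $\Omega_n$ of positive measure form a \emph{van Hove sequence} if $|\{x:\mathrm d(x,\partial\Omega_n)\leq t\}|=o(|\Omega_n|)$ for every $t$. For $s>0$, the energy of $N$ points in $\Omega$ is
$$H_\Omega=\sum_{i<j}g(x_i-x_j)-\sum_ig*1_\Omega(x_i)+\frac12\int_\Omega g*1_\Omega .$$
For any law $P$ we denote by $P[A]$ the law of $\tau_uX$, where $u$ is uniform in $A$ and independent of $X$.

\begin{thm}[Equilibrium equations for general domains]\label{thm_dom}
Let $0<s<d$ and $\mu\in\R$. Let $A_n\subseteq\Omega_n$ be van Hove sequences with $\liminf|A_n|/|\Omega_n|>0$, and let $P_n$ be the probability proportional to $e^{-\beta(H_{\Omega_n}-\mu N)}\Pi_{\Omega_n}$. Then $P_n[A_n]$ is tight. Its limit points minimize $F$, and hence are equilibrium states.
\end{thm}

Theorems \ref{thm_var} and \ref{thm_dom} rest on two sliding estimates, proved in Sections \ref{sec:lower} and \ref{sec:cut}. The first plays the part of the subaverage property of \cite{HLS}. For $s>0$ we put
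$$H^+_\Omega=\sum_{i<j}v(x_i-x_j)+\frac12\int w*(X-1_\Omega)\,d(X-1_\Omega),\qquad w_0=\frac12\Big(w(0)+\int v\Big).$$

\begin{prop}[Lower bound by sliding]\label{prop_lower}
Consider one of the two situations:
\begin{itemize}
\item $P_n$ is a translation invariant law on the torus $\Omega_n=C_{L_n}$, and $H_n=H_{L_n,R_n}$ with $L_n\geq R_n\to\infty$;
\item $s>0$, $P_n$ is a law on the $n$-th set $\Omega_n$ of a van Hove sequence, and $H_n=H^+_{\Omega_n}$.
\end{itemize}
If $\E_nH_n\leq C|\Omega_n|$, then $P_n[\Omega_n]$ is tight. If in addition it converges to $P$, then $P$ is stationary and
\begin{equation}
W(P)\leq\liminf\frac{\E_nH_n}{|\Omega_n|},\qquad \ent(P)\leq\liminf\frac{\Ent_{\Omega_n}(P_n)}{|\Omega_n|}.
\label{lower}
\end{equation}
Suppose that $\Omega_n$ is split into two van Hove sequences, with limiting volume fractions $t,1-t>0$ and limiting averages $P^1,P^2$. Then $W(P)$ may be replaced by $tW(P^1)+(1-t)W(P^2)$ in \eqref{lower}, and likewise for the entropy.
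\end{prop}

The second says that a state can be cut along a large tile at no cost, provided one averages over the orientation of the tile.

\begin{prop}[Cutting along a rotated tile]\label{prop_cut}
Let $0<s<d$ and $W(P)<\infty$. Then
$$e_\ell(P):=\ell^{-d}\int_{SO(d)}\E\,H_{OC_\ell}(X\cap OC_\ell)\,dO\ \longrightarrow\ W(P)-w_0\qquad(\ell\to\infty).$$
\end{prop}

\begin{remark}\rm
The rotations are needed when $s\leq d-2$. A randomly shifted copy of $\Z^d$, cut by a cube parallel to the axes, can carry a surface charge of energy $\ell^{2d-2-s}\geq\ell^d$.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm_per}: periodic systems}

We begin with a general estimate, which will also serve for Theorem \ref{thm_var}. For $r\geq1$ let $[f]_r=\sup_y|f(y)|(1+|y|/r)^{-d-3}$. If $\chi$ is a Schwartz function and $\chi_r=r^{-d}\chi(\cdot/r)$, then
\begin{equation}
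[\chi_r*f]_r\leq C_\chi\, r^{-d}\int|f(y)|(1+|y|/r)^{-d-3}dy .
\label{Peetre}
\end{equation}

\begin{lemma}[Slow fields tested against the charge]\label{lem_band}
Let $P$ be stationary with finite second moment, let $\hat\chi$ be supported in $B_2$, and let $1\leq a\leq r$. For $j=0,1$,
\begin{equation}
\E\Big|\int\chi_r\,\nabla^j(\Phi_r-\Phi_a)\,d(X-1)\Big|\leq C\sum_{t=a,2a,4a,\dots\,\leq r}t^{\alpha-j}S(B_{8/t}).
\label{band}
\end{equation}
There is also a random variable $\Delta_r$ with $\E\Delta_r\leq CS(B_{8/r})^{1/2}$ such that, whenever $\hat f$ is supported in $B_{2/r}$,
\begin{equation}
\Big|\int\chi_rf\,d(X-1)\Big|\leq\Delta_r[f]_r .
\label{top}
\end{equation}
\end{lemma}

\begin{proof}
Let $q_t=\theta_{t/4}*(X-1)$, so that $\E q_t(y)^2\leq S(B_{8/t})$. If $t\leq r$ and $\hat f$ is supported in $B_{2/t}$, then $\chi_rf$ is unchanged by convolution with $\theta_{t/4}$. Hence $\int\chi_rf\,d(X-1)=\int\chi_rfq_t$.

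Taking $t=r$ gives \eqref{top} with $\Delta_r=C[q_r]_r$. Its expectation is bounded by \eqref{Peetre}, since $q_r=\theta_{r/8}*q_r$.

For \eqref{band}, write $\nabla^j(\Phi_r-\Phi_a)$ as the sum of the fields $f_t=\nabla^j(\Phi_{\min(2t,r)}-\Phi_t)$. The Fourier multiplier which maps $X-1$ to $f_t$ is supported in $\{1/(2t)\leq|k|\leq2/t\}$ and bounded by $Ct^{\alpha-j}$. Thus $\E|f_t(y)|^2\leq Ct^{2\alpha-2j}S(B_{8/t})$, and the Cauchy--Schwarz inequality concludes.
\end{proof}

\noindent\textbf{Step 1.} \textit{The periodic gas satisfies the assumptions.}
Take $R=L$ and $U=0$. Only \textbf{(A3)} needs a proof. Divide the torus into $N$ cells $D_i$ of volume one and bounded diameter, for instance by running through $\lfloor L\rfloor^d$ equal cubes along a path of adjacent cubes. Put one independent uniform point in each cell. This law has entropy $N$, and its mean energy is at most
$$CN+\frac12\sum_i\iint_{D_i^2}\big(w_L\per(0)-w_L\per(x-y)\big)dx\,dy\leq C'N,$$
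because $|\nabla^2w_L\per|\leq L^{-d}\sum_{k\neq0}|k|^2\hat w(k)\leq C$ for $\alpha<d+2$. The Gibbs state minimizes $\beta\E H+\Ent$ among laws of $N$ points, and $\Ent\geq0$. This gives \textbf{(A3)}.

\medskip

\noindent\textbf{Step 2.} \textit{A priori bounds and the insertion formula.}
Consider now any sequence satisfying \textbf{(A1)}--\textbf{(A3)}. We often omit the index $n$, and constants never depend on it. Since $v>0$, and $\hat w_R\geq cr^\alpha$ on $B_{8/r}$ for $1\leq r\leq R$, we have
\begin{equation}
\E X(C_1)^2\leq C,\qquad S(B_{8/r})\leq Cr^{-\alpha}\quad(1\leq r\leq R).
\label{apriori}
\end{equation}
In particular $\E(NL^{-d}-1)^2=S(\{0\})\to0$, and the intensity $\rho$ of $P_n$ tends to $1$. The sequence is tight. We assume that $P_n\to P$, and then $W(P)<\infty$ by Proposition \ref{prop_lower}.

Define
$$\phi=(v+w_R)*(X-1),\qquad K_r=\theta_r*(v+w_R),\qquad\psi_r=\theta_r*\phi .$$
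As $\hat v+\hat w_R=\hat g$ outside $B_{2/R}$, we have for $1\leq r\leq R/2$
\begin{equation}
v+w_R=g_r+K_r,\qquad \phi=\Phi_r+\psi_r,
\label{split}
\end{equation}
\begin{equation}
|\nabla^2K_r\per|\leq L^{-d}\sum_{0<|k|\leq2/r}|k|^2\hat g(k)\leq Cr^{-s-2}.
\label{hess}
\end{equation}
We always let $n\to\infty$ before $r\to\infty$.

On the torus, adding or removing a particle includes its periodic images. Put
$$\bar p(X)=L^{-d}\int_{C_L}p(X\cup y)\,dy,\qquad\lambda(x,X)=\frac{p(X\cup x)}{\bar p(X)},\qquad P'_n=\rho^{-1}\bar p\;\Pi_{C_L}.$$
Mecke's formula gives
\begin{equation}
\E\sum_{x\in X\cap C_L}f(x,X\setminus x)=\rho\int_{C_L}\E'\big[\lambda(x,X)f(x,X)\big]dx .
\label{insert}
\end{equation}
The measure $P'_n$ is a translation invariant probability, and $\lambda(\cdot,X)$ has mean one over the torus. Together with \textbf{(A1)} and \textbf{(A2)}, this yields
\begin{equation}
\E'\lambda(x,X)=1,\qquad\log\lambda(x,X)=-\beta\phi(x,X)+c(X)+O(\eps_n),
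\label{lambda}
\end{equation}
where $c(X)$ does not depend on $x$. For a bounded local function $f$, \eqref{insert} gives $\rho\,\E'f=\E[NL^{-d}f]+O(L^{-d})$. The intensity of $P_n'$ is bounded by \eqref{apriori}. Hence $P_n'\to P$ as well.

\medskip

\noindent\textbf{Step 3.} \textit{The case $s>0$.}
Let $g^0$ be $(v+w_R)\per$ minus its mean over the torus. Since $v\geq0$, $0\leq\hat w_R\leq\hat w$ and $\alpha<d$,
$$\sum_{i\neq j}g^0(x_i-x_j)\geq-\frac{N^2}{L^d}\int v-\frac N{L^d}\sum_{k\neq0}\hat w(k)\geq-C\Big(\frac{N^2}{L^d}+N\Big).$$
Multiply the second relation of \eqref{lambda} by $\lambda-1$ and average over the torus. The constant $c(X)$ disappears. By \eqref{insert} and \eqref{apriori},
$$\rho\,\E'\big[(\lambda-1)\log\lambda\big]\leq-\frac\beta{L^d}\,\E\sum_{i\neq j}g^0(x_i-x_j)+C\eps_n\leq C .$$
Therefore, at every point $x$,
\begin{equation}
\E'\big[(1+\lambda)|\log\lambda|\big]\leq C .
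\label{LlogL}
\end{equation}

Consider the stationary field $\zeta=\theta*\log\lambda$. By \eqref{LlogL} we have $\E'\sup_{C_1}(|\zeta|+|\nabla\zeta|)\leq C$, so its laws are tight for the norm $[\,\cdot\,]_1$. Along a subsequence, the pair $(X,\zeta)$ under $P_n'$ converges in law to a stationary pair, in which $X$ has law $P$ and $\E|\zeta(0)|<\infty$.

By \eqref{split} and \eqref{lambda}, $\log\lambda-\theta_r*\log\lambda=-\beta\Phi_r+O(\eps_n)$. We use this for $r=1$, and for $r\geq2$, when $\theta_r*\theta=\theta_r$. It gives
\begin{equation}
\lambda=e^{-\beta\Phi_1+\zeta+O(\eps_n)},\qquad\beta(\Phi_r-\Phi_1)=\theta_r*\zeta-\zeta+O(\eps_n).
\label{zeta}
\end{equation}
The second relation holds without error term for the limiting pair. By the ergodic theorem, $\theta_r*\zeta(0)$ converges in $L^1$ to a translation invariant variable $\bar\zeta$. Also $\E\sup_\Lambda|\nabla\theta_r*\zeta|\leq C_\Lambda/r$ for every ball $\Lambda$. Thus $P$ has a renormalized potential, namely $\beta\Phi=\beta\Phi_1-\zeta+\bar\zeta$.

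Let $f$ be bounded, continuous, local in $X$ and compactly supported in $x$. The function $e^{-\beta\Phi_1(x,X)}$ is continuous in $X$. Both sides of \eqref{insert} involve uniformly integrable variables, by \eqref{apriori} and \eqref{LlogL}. Using \eqref{zeta}, we find in the limit
$$\E\sum_{x\in X}f(x,X\setminus x)=\int\E\big[e^{\bar\zeta}e^{-\beta\Phi(x,X)}f(x,X)\big]dx .$$
This is \eqref{GNZ} with $z=\E[e^{\bar\zeta}|X]$. This function is positive and invariant, and it is finite because the left side is. We replace it by a tail version. The theorem is proved for $s>0$.

\medskip

\noindent\textbf{Step 4.} \textit{The case $s\leq0$: growth of the potential.}
Fix $\sigma$ with
$$|s|<\sigma<\min(2,1+\alpha/2).$$
Let $X'$ have law $\lambda(0,\cdot)P'_n$, let $X=X'\cup0$, and write $\E^0$ for the expectation. By \eqref{insert} this is the Palm measure of $P_n$, that is, the system seen from a typical particle. We decompose $\phi(y,X')-\phi(0,X')=A(y)+A'(y)$, where
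\begin{align*}
A(y)&=w_R*X(y)-w_R*X(0),\\
A'(y)&=v*X'(y)-v*X'(0)+w_R\per(0)-w_R\per(y).
\end{align*}

We first bound $A'$. We have $\E^0[v*X'(0)]\leq C$ by \textbf{(A3)}, and $\int_{C_1+u}\E^0[v*X(y)]\,dy\leq C$ by \eqref{apriori}. Moreover, since $\sigma-\alpha>-d$,
$$0\leq w_R\per(0)-w_R\per(y)\leq2|y|^\sigma L^{-d}\sum_{k\neq0}|k|^\sigma\hat w(k)\leq C|y|^\sigma .$$
Hence $\int_{C_1+u}\E^0|A'(y)|\,dy\leq C(1+|u|)^\sigma$.

For $A$ we combine two one-sided bounds. The first is
$$\rho\,\E^0A(y)=L^{-2d}\sum_k\hat w_R(k)\big(\cos(k\cdot y)-1\big)\,\E\Big|\sum_je^{ik\cdot x_j}\Big|^2\leq0 .$$
The second is $\E^0[\lambda(y,X')/\lambda(0,X')]\leq\E'\lambda(y,\cdot)=1$. By \eqref{lambda} it implies $\E^0e^{-\beta(A+A')(y)}\leq C$. Consequently
$$\E^0|A(y)|\leq2\,\E^0A(y)_-\leq C+2\,\E^0|A'(y)| .$$
Up to a random constant, $\phi(y,X)$ equals $A(y)+v*X(y)$. Derivatives of $\theta_r$ annihilate this constant, so \eqref{Peetre} gives
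\begin{equation}
\E^0[\nabla^j\psi_r]_r\leq Cr^{\sigma-j},\qquad j=1,2 .
\label{Palm}
\end{equation}

We return to $P_n$. Since $[f]_r\leq(1+|x|/r)^{d+3}[f(x+\cdot)]_r$, we obtain from \eqref{Palm}
$$\E\Big[\sum_{x\in X}|\theta_r(x)|\;[\nabla^j\psi_r]_r\Big]\leq Cr^{\sigma-j}.$$
Let $G_r$ be the event $\theta_r*X(0)\geq1/2$. With \eqref{apriori} we conclude that
\begin{equation}
P_n(G_r^c)\leq Cr^{-\alpha},\qquad\E\big(1_{G_r}[\nabla^j\psi_r]_r\big)\leq Cr^{\sigma-j},\quad j=1,2 .
\label{growth}
\end{equation}
Let us call a quantity \emph{negligible} if it tends to zero in $P_n$-probability when $n\to\infty$ and then $r\to\infty$. By \eqref{growth}, $[\nabla^2\psi_r]_r$ is negligible. The next two steps prove the same for $\nabla\psi_r(0)$.

\medskip

\noindent\textbf{Step 5.} \textit{The mean force on a large cloud.}
Fix a coordinate derivative $\partial$. Let $\xi=\theta_r\per$ and $D=\sum_i\xi(x_i)\partial_{x_i}$. We claim that
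$$Y:=\int\theta_r\,\partial\psi_1\,dX=\sum_{i,j}\xi(x_i)\,\partial K_1\per(x_i-x_j)$$
is negligible.

Suppose that $k$ is odd, and that $|x||k(x)|$ is bounded and rapidly decreasing. By symmetrization and \eqref{apriori},
\begin{equation}
\E\Big|\sum_{x\neq y}\theta_r(x)k(x-y)\Big|\leq\frac12\,\E\sum_{x\neq y}|\theta_r(x)-\theta_r(y)|\,|k(x-y)|\leq\frac{C_k}r,
\label{anti}
\end{equation}
the sums being over pairs of points of $X$. As $s\leq0$, this applies to $k=\partial g_1$. By \eqref{split}, it shows that $\E|DH_{L,R}-Y|\leq C/r$.

For each $N$ the density $p$ belongs to $W^{1,1}$ of the torus. An integration by parts, as in the usual derivation of loop equations, gives
$$\E\Big[\tanh(Y)\Big(\beta DH_{L,R}+DU-\sum_i\partial\xi(x_i)\Big)\Big]=\E\big[\tanh'(Y)\,DY\big].$$
Therefore
\begin{equation}
\beta\,\E[Y\tanh Y]\leq C/r+C\eps_n+\E|DY| .
\label{Stein}
\end{equation}
Now
$$DY=\sum_i\big(\xi\,\partial\xi\,\partial\psi_1+\xi^2\partial^2\psi_1\big)(x_i)-\sum_{i,j}\xi(x_i)\xi(x_j)\,\partial^2K_1\per(x_i-x_j).$$
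Since $|\xi|\leq Cr^{-d}$, the first sum is $O(r^{-d})$ in $L^1$, by \eqref{Palm} at scale one. In the second we write $K_1=(g_a-g_1)+K_a$ for a fixed $a\geq1$, and we use \e{}qref-free bounds already at hand, namely \eqref{apriori} for the first part and \eqref{hess} for the second. We find
$$\E|DY|\leq C_ar^{-d}+Ca^{-s-2}.$$
As $s>-2$ and $a$ is arbitrary, \eqref{Stein} proves the claim.

\medskip

\noindent\textbf{Step 6.} \textit{Remote charges exert no force.}
For $r\geq2$,
$$Y-\partial\psi_r(0)=\int\theta_r\,\partial\psi_1\,d(X-1).$$
We insert $\psi_1=(\Phi_a-\Phi_1)+(\Phi_r-\Phi_a)+\psi_r$, with $a$ fixed, and estimate the three contributions.
\begin{itemize}
\item The first is at most $C_a/r$ in $L^1$. Use \eqref{anti} with $k=\partial(g_a-g_1)$ for the integral against $X$, and integrate by parts in the integral against $dx$.
\item The second is at most $C/a$ in $L^1$, by \eqref{band} with $j=1$ and \eqref{apriori}.
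\item The third is at most $\Delta_r[\nabla\psi_r]_r$, by \eqref{top}. By \eqref{apriori} and \eqref{growth}, this is $O(r^{\sigma-1-\alpha/2})$ in probability. It is negligible by the choice of $\sigma$.
\end{itemize}
Since $a$ is arbitrary, $\nabla\psi_r(0)$ is negligible. Together with \eqref{growth} for $j=2$, this proves that
\begin{equation}
\sup_\Lambda|\nabla\psi_r|\quad\text{is negligible, for every ball }\Lambda .
\label{far}
\end{equation}

\noindent\textbf{Step 7.} \textit{The DLR equations for $s\leq0$.}
We have $\Phi_{r'}-\Phi_r=\psi_r-\psi_{r'}$, and $\sup_\Lambda|\nabla(\Phi_{r'}-\Phi_r)|$ is a continuous function of $X$. By \eqref{far}, it tends to zero in $P$-probability as $r,r'\to\infty$. As $\Phi_r-\Phi_1-c_r$ vanishes at the origin, $P$ has a renormalized potential.

Let $\Lambda$ be a ball and $m=X(\Lambda)$. Let $\gamma$ be the kernel which keeps $X_{\Lambda^c}$ and resamples $m$ points of $\Lambda$ with the weight \eqref{def_B}. Define $\gamma_r$ in the same way, with $g_r$ and $\Phi_r$ in place of $g$ and $\Phi$.

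Under $P_n$, condition on $m$ and on the particles of the torus outside $\Lambda$. By \eqref{split}, \eqref{hess} and \textbf{(A2)}, the logarithm of the conditional density differs from that of $\gamma_r$ by a function whose oscillation on $\Lambda^m$ is at most
$$C_\Lambda\Big(m\sup_\Lambda|\nabla\psi_r|+m^2r^{-s-2}+m\eps_n+m^2\eps_{n,r}\Big).$$
Here $\eps_{n,r}$ accounts for the periodic images of $g_r$, and tends to zero as $n\to\infty$. The whole expression is negligible. Hence, for bounded continuous local $f$,
$$\lim_{r\to\infty}\limsup_{n\to\infty}\big|\E_n[f-\gamma_rf]\big|=0 .$$
The function $\gamma_rf$ is continuous at every $X$ with no point on $\partial\Lambda$, so we may replace $P_n$ by $P$. Finally $\gamma_rf\to\gamma f$ almost surely along the chosen sequence of radii. Thus $P\gamma=P$, which is the DLR equation in $\Lambda$. \qed

\subsection{Proof of Theorem \ref{thm_rigid}: rigidity}

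For $s>0$ the statement is immediate from the definition. For $s\leq0$ we adapt the argument with Campbell measures given in \cite{DHLM} for the one-dimensional log gas. The point is that $g\to-\infty$ at infinity.

Suppose that $X(\Lambda)$ is not a function of $X_{\Lambda^c}$. Then there are $m\geq0$ and $k\geq1$ such that the laws of $X_{\Lambda^c}$ on the events $X(\Lambda)=m$ and $X(\Lambda)=m+k$ are not mutually singular. Draw $Y$ from a probability which is absolutely continuous with respect to both. Draw independent uniform points $y_1,\dots,y_{m+k}$ in $\Lambda$, and put
$$X^-=Y\cup\{y_1,\dots,y_m\},\qquad X^+=Y\cup\{y_1,\dots,y_{m+k}\}.$$
By the DLR equations, the laws of $X^\pm$ are absolutely continuous with respect to $P$.

By the DLR equations again and \eqref{add}, there is a $\sigma$-finite measure $M$ such that
\begin{equation}
\E\sum_{\mathbf x}f(\mathbf x,X\setminus\mathbf x)=\iint f(\mathbf x,X)\,\cB(\mathbf x|X)\,d\mathbf x\,M(dX),
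\label{Campbell}
\end{equation}
where $\mathbf x$ runs over the $k$-tuples of distinct points of $X$. Indeed, the equation in a ball gives this form for tuples in that ball, and the resulting measure $M$ does not change when the ball grows.

Let $h$ be the density of the part of $M$ which is absolutely continuous with respect to $P$. Since $X^-$ is obtained by removing $k$ points from $X^+$, its law is absolutely continuous with respect to $M$, as well as to $P$. So $h(X^-)>0$ almost surely. Define
$$J(u,X)=h(X)\int_{(B_1+u)^k}\cB(\mathbf x|X)\,d\mathbf x .$$
Restrict \eqref{Campbell} to $\mathbf x\in(B_1+u)^k$ and take the marginal in $X$. Then $J(u,\cdot)$ is the density of its absolutely continuous part. By stationarity, $J(u,X)=J(0,\tau_uX)$ for $P$-almost every $X$. This has two consequences.

First, the event $\{h>0\}=\{J(u,\cdot)>0\}$ is invariant, and so agrees almost surely with a tail event. Therefore $h(X^+)>0$ almost surely.

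Second, the law of $J(u,\cdot)$ under $P$ does not depend on $u$. By absolute continuity, $\log J(u,X^+)$ and $\log J(u,X^-)$ stay bounded in probability as $|u|\to\infty$.

On the other hand, \eqref{add} gives
$$\log\frac{J(u,X^+)}{J(u,X^-)}\geq-\beta k\sum_{j>m}\ \sup_{x\in B_1+u}g(x-y_j)-C(X^-,X^+),$$
which tends to $+\infty$ almost surely. This is a contradiction. \qed

\subsection{Proof of Theorem \ref{thm_var}: variational principle}

The trial state used in Step 1 of the proof of Theorem \ref{thm_per}, averaged over translations, shows with Proposition \ref{prop_lower} that $\inf F<\infty$. The sublevel sets of $F$ are tight, and $F$ is lower semi-continuous (see Section \ref{sec:lower}). Hence minimizers exist.

In Steps 1 and 2 we show that any minimizer $P$ is the limit of a sequence satisfying \textbf{(A1)}--\textbf{(A3)}. Steps 3 and 4 give the converse.

\medskip

\noindent\textbf{Step 1.} \textit{Placing $P$ in a torus.}
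For a translation invariant law $Q$ on the torus let
$$\cF_{L,R}(Q)=\beta W_R(Q)+L^{-d}\Ent_{C_L}(Q).$$
Draw $X$ from $P$, keep $X\cap C_{L-1}$, extend it periodically and apply a uniform translation. The resulting law $Q_L$ converges to $P$ as $L\to\infty$. By convexity,
$$\Ent_{C_L}(Q_L)\leq\Ent_{C_{L-1}}(P)+|C_L\setminus C_{L-1}|\leq L^d\ent(P)+O(L^{d-1}).$$
Points of different copies are at distance at least one. Since $v$ and $w_R$ decrease rapidly and $P$ has a finite second moment, $W_R(Q_L)\leq W_R(P)+C_R/L$. Recall that $W_R\leq W$. Taking $R_n=n$ and $L_n$ large enough, we get laws $Q_n\to P$ such that
\begin{equation}
\limsup\cF_n(Q_n)\leq F(P)=\min F,\qquad\cF_n:=\cF_{L_n,R_n}.
\label{trial}
\end{equation}

\noindent\textbf{Step 2.} \textit{Saturating the lower bound.}
We select $P$ by perturbing the interaction, a device familiar from lattice systems \cite{Israel}. Choose nonnegative functions $\varphi_i\in C_c^\infty$, $i\geq1$, such that the expectations of $f_i(X)=\exp(-\int\varphi_i\,dX)$ determine the law of $X$. Put
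$$I(Q)=\sum_ia_i(\E_Qf_i-\E_Pf_i)^2,\qquad a_i=\frac{2^{-i}}{1+\|\varphi_i\|_{L^1}+\|\nabla\varphi_i\|_{L^1}}.$$
Let $P_n$ minimize $\cF_n+I$. It exists because the sublevel sets of the entropy are compact for setwise convergence, for which $I$ is continuous and the energy is lower semi-continuous.

By \eqref{trial}, the sequence $P_n$ satisfies \textbf{(A3)}. If $Q$ is one of its limit points, Proposition \ref{prop_lower} and \eqref{trial} give
$$F(Q)+I(Q)\leq\min F .$$
Each term on the left must then take its least possible value. So $I(Q)=0$, and $P_n\to P$.

Since $\cF_n$ is convex and $I$ is quadratic, $P_n$ also minimizes the linearized functional
$$Q\mapsto\cF_n(Q)+\sum_it_{n,i}\,\E_Qf_i,\qquad t_{n,i}=2a_i(\E_{P_n}f_i-\E_Pf_i).$$
By the Gibbs variational principle in finite volume, \textbf{(A1)} holds with $m_n$ constant and
$$U_n(X)=\sum_it_{n,i}\int_{C_{L_n}}f_i(\tau_uX)\,du .$$
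Then \textbf{(A2)} holds with $\eps_n=\sum_i|t_{n,i}|(\|\varphi_i\|_{L^1}+\|\nabla\varphi_i\|_{L^1})$, which tends to zero because $P_n\to P$. By Theorem \ref{thm_per}, $P$ is an equilibrium state.

\medskip

\noindent\textbf{Step 3.} \textit{The mean potential felt by a particle.}
Let now $s>0$ and let $P$ be any equilibrium state. For $r'\geq2r$ we have $\Phi_{r'}-\Phi_r=\theta_r*\Phi_{r'}$. Letting $r'\to\infty$ we get
\begin{equation}
\Phi=\Phi_r+\theta_r*\Phi .
\label{Phi_split}
\end{equation}
In particular $\theta_r*\Phi\to0$ in $L^1$, so $\Phi$ has mean zero in almost every ergodic component. Multiplying $f$ in \eqref{GNZ} by invariant tail functions shows that these components also satisfy \eqref{GNZ}. As $W$ is affine and the entropy is convex, it suffices to show that they minimize $F$. We thus assume that $P$ is ergodic, so that $z$ is constant.

Let $\E^0$ be the Palm expectation and
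$$e=\E^0\Phi(0,X\setminus0).$$
By \eqref{GNZ} we have $\E^0e^{\beta\Phi(0,X\setminus0)}=z$, so $e$ is well defined in $[-\infty,\infty)$. We claim that
\begin{equation}
e=2\big(W(P)-w_0\big).
\label{virial}
\end{equation}
The function $k_r=g_r-v$ is Schwartz, with $\hat k_r=(1-\hat\theta(r\cdot))\hat w-\hat\theta(r\cdot)\hat v$. Hence
\begin{align*}
e^{(r)}:=\E^0\Phi_r(0,X\setminus0)&=\E^0\sum_{y\in X\setminus0}v(y)-\int v+\int\hat k_r\,dS-k_r(0)\\
&\longrightarrow2\big(W(P)-w_0\big)\qquad(r\to\infty).
\end{align*}

It remains to compare $e$ with $e^{(r)}$. Take $\chi\geq0$ as in Lemma \ref{lem_band}, with $\int\chi=1$, and let $\ell\geq r$. By \eqref{add} and \eqref{Phi_split},
\begin{multline*}
\sum_{x\in X}\chi_\ell(x)\Big(\Phi(x,X\setminus x)-\Phi_r(x,X\setminus x)+\theta_r*g(0)\Big)\\
=\int\chi_\ell\,(\theta_r*\Phi)\,dx+\int\chi_\ell\,(\theta_\ell*\Phi)\,d(X-1)+\int\chi_\ell\,(\Phi_\ell-\Phi_r)\,d(X-1).
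\end{multline*}
Let $\ell\to\infty$. By the ergodic theorem, the left side tends in probability to $e-e^{(r)}+\theta_r*g(0)$; if $e=-\infty$ this follows by truncation. The first term on the right tends to zero. So does the second, in probability, by \eqref{top}: we have $\E\Delta_\ell\to0$, and $\E[\theta_\ell*\Phi]_\ell\leq C$ by \eqref{Peetre}. By \eqref{band}, the $L^1$ norm of the third is at most
$$\eta(r):=C\int_{B_{8/r}}|k|^{-\alpha}dS(k).$$
Fatou's lemma gives $|e-e^{(r)}+\theta_r*g(0)|\leq\eta(r)$. Since $\eta(r)\to0$, we obtain \eqref{virial}.

\medskip

\noindent\textbf{Step 4.} \textit{Comparison in a rotated tile.}
Let $Q$ be a minimizer and $T=OC_\ell$. The function
$$\Psi=\Phi(\cdot,X_{T^c})+g*1_T=\Phi-g*(X_T-1_T)$$
has expectation zero at every point. Given $X_{T^c}$, the law of $X_T$ is the Gibbs measure with activity $z$ and energy $Y\mapsto H_T(Y)+\int\Psi\,dY$. Its free energy is thus at most that of the restriction of $Q$ to $T$.

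We take the expectation of this inequality. The terms containing $\log z$ cancel, since both laws have intensity one. By convexity of the entropy, we obtain
$$\beta\,\E_PH_T+\beta\,\E_P\int_T\Psi\,dX+\Ent_T(P)\leq\beta\,\E_QH_T+\Ent_T(Q).$$
From the definition of $\Psi$ we have $\E_P\int_T\Psi\,dX=|T|e-2\,\E_PH_T$, all terms being integrable by Step 3. Averaging over $O$ gives
$$\beta\big(e-e_\ell(P)\big)+\ell^{-d}\int_{SO(d)}\Ent_{OC_\ell}(P)\,dO\leq\beta e_\ell(Q)+\ent(Q).$$
We let $\ell\to\infty$ and use Proposition \ref{prop_cut}, \eqref{virial} and Fatou's lemma. The result is $F(P)\leq F(Q)$. \qed

\subsection{Proof of Theorem \ref{thm_dom}: general domains}

The law $P_n$ minimizes
$$\mathcal G_n=|\Omega_n|^{-1}\big(\beta\,\E(H_{\Omega_n}-\mu N)+\Ent_{\Omega_n}\big).$$

\noindent\textbf{Step 1.} \textit{Upper bound.}
Let $Q$ minimize $F$. Tile $\R^d$ by translates of $OC_\ell$. Put independent samples of $Q$ in the tiles contained in $\Omega_n$, and an independent Poisson process in the rest of $\Omega_n$. The mean density equals that of the background. So the different pieces have zero mean interaction, as in \cite{LLS}, and the Poisson piece has zero mean energy and entropy. The tiles used fill a fraction $1-o(1)$ of $\Omega_n$. Averaging over $O$, we find
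$$\limsup\mathcal G_n(P_n)\leq\beta e_\ell(Q)+\ent(Q)-\beta\mu .$$
By Proposition \ref{prop_cut},
\begin{equation}
\limsup\mathcal G_n(P_n)\leq\min F-\beta(w_0+\mu).
\label{upper}
\end{equation}

\noindent\textbf{Step 2.} \textit{Lower bound on $A_n$ and on its complement.}
We have
\begin{equation}
H_\Omega=H^+_\Omega-\frac{w(0)}2N-\sum_iv*1_\Omega(x_i)+\frac12\int_\Omega v*1_\Omega .
\label{Hplus}
\end{equation}
Let $N_j=X(C_1+j)$ for $j\in\Z^d$. Only $O(|\Omega_n|)$ of these cubes meet $\Omega_n$, and $H^+_{\Omega_n}\geq c\sum_jN_j(N_j-1)$. Hence $H_{\Omega_n}-\mu N\geq\frac12H^+_{\Omega_n}-C|\Omega_n|$. By \eqref{upper},
$$\E_nH^+_{\Omega_n}+\E_n\sum_jN_j^2\leq C|\Omega_n| .$$
The averaged laws are therefore tight, and their local particle numbers are uniformly integrable. By the Cauchy--Schwarz inequality, a boundary layer of fixed width holds $o(|\Omega_n|)$ particles on average. The limits of $P_n[\Omega_n]$ have finite energy by Proposition \ref{prop_lower}, hence intensity one. So $\E_nN/|\Omega_n|\to1$, and \eqref{Hplus} gives
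$$\E_n\big(H_{\Omega_n}-H^+_{\Omega_n}\big)=-w_0|\Omega_n|+o(|\Omega_n|).$$

Pass to a subsequence along which $P_n[A_n]\to P^1$ and $|A_n|/|\Omega_n|\to t>0$. If $t<1$, then $\Omega_n\setminus A_n$ is a van Hove sequence, and we may assume that $P_n[\Omega_n\setminus A_n]\to P^2$. Proposition \ref{prop_lower} and \eqref{upper} yield
$$tF(P^1)+(1-t)F(P^2)\leq\min F,$$
where the second term is absent if $t=1$. Since $F(P^2)\geq\min F$, the law $P^1$ is a minimizer. By Theorem \ref{thm_var} it is an equilibrium state. \qed

\subsection{Proof of Proposition \ref{prop_lower}: lower bound by sliding}\label{sec:lower}

The energy bound and the positivity of $v$ give $\E_nN\leq C|\Omega_n|$, hence tightness. The van Hove property makes the limits stationary.

Let $f$ be a Schwartz function with $|\hat f|^2\leq\hat w$. As $\hat f$ is bounded, we also have $|\hat f|^2\leq\hat w_{R_n}$ for large $n$. By Plancherel's formula,
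\begin{equation}
H_n\geq\frac12\int_{\Omega_n}\Big(\sum_{x\in X\cap(C_1+u)}\ \sum_{y\in X\setminus x}v(x-y)+\big|f*(X-1_{\Omega_n})(u)\big|^2\Big)du,
\label{slide_H}
\end{equation}
where $1_{\Omega_n}$ is replaced by $1$ on the torus. Outside a set of $u$ of measure $o(|\Omega_n|)$, the function $f*1_{\Omega_n}(u)$ is $\int f+o(1)$. Both terms in \eqref{slide_H} are nonnegative and lower semi-continuous in $\tau_uX$, at configurations with no point on $\partial C_1$. By Fatou's lemma, $\liminf\E_nH_n/|\Omega_n|$ is at least \eqref{def_W} with $|\hat f|^2$ in place of $\hat w$. We let $|\hat f|^2$ increase to $\hat w$ and obtain the first inequality in \eqref{lower}.

For the entropy we apply superadditivity to the tiling by the cubes $C_\ell+u+\ell j$, $j\in\Z^d$, and we average over its position $u$. This gives
\begin{equation}
\Ent_{\Omega_n}(P_n)\geq\ell^{-d}\int_{\{u\,:\,C_\ell+u\subseteq\Omega_n\}}\Ent_{C_\ell+u}(P_n)\,du .
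\label{slide_S}
\end{equation}
By convexity and lower semi-continuity, the lower limit of the right side divided by $|\Omega_n|$ is at least $\ell^{-d}\Ent_{C_\ell}(P)$. We then let $\ell\to\infty$.

When $\Omega_n$ is split in two, we split the integrals in \eqref{slide_H} and \eqref{slide_S} accordingly and treat each part in the same way. The argument also shows that, on stationary laws, $W$ and $\ent$ are suprema of lower semi-continuous functions. \qed

\subsection{Proof of Proposition \ref{prop_cut}: cutting along a rotated tile}\label{sec:cut}

Let $\kappa$ be the truncated pair correlation measure, defined by
$$\E\sum_{x\neq y}f(x,y-x)=\iint f(x,y)\,dx\,\big(\kappa(dy)+dy\big).$$
The average over rotations produces the kernel of Graf and Schenker \cite{GS} for the cube:
$$e_\ell(P)=\frac12\int g\,h_\ell\,d\kappa,\qquad h_\ell(y)=\ell^{-d}\int_{SO(d)}|C_\ell\cap(C_\ell+Oy)|\,dO .$$
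We have $0\leq h_\ell\leq1$, $h_\ell\to1$ pointwise, and
\begin{equation}
0\leq\hat h_\ell(k)\leq C\ell^d(1+\ell|k|)^{-d-1}.
\label{hhat}
\end{equation}
To prove \eqref{hhat} we may take $\ell=1$. Then $\hat h_1(k)$ is the mean of $\prod_j4\sin^2(p_j/2)/p_j^2$ over the sphere $|p|=|k|$. Where $|p_d|$ is the largest coordinate, the last factor is at most $C|k|^{-2}$. The integral of the other factors over this part of the sphere is bounded, as one sees by projecting on $\R^{d-1}$. Dividing by the area gives $C|k|^{-d-1}$.

By dominated convergence, $\frac12\int vh_\ell\,d\kappa$ tends to the first term of \eqref{def_W} minus $\frac12\int v$.

For the long range part, $\hat w$ is integrable because $s>0$, and $\widehat{wh_\ell}=(2\pi)^{-d}\hat w*\hat h_\ell$. Split this convolution according to whether the argument of $\hat w$ is larger or smaller than $|k|/2$. For $\ell\geq1$, \eqref{hhat} gives
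$$0\leq\widehat{wh_\ell}(k)\leq\hat w(k/2)+\frac{C\ell^d}{(1+\ell|k|)^{d+1}}\int_{B_{|k|/2}}\hat w\ \leq\ C\min\big(|k|^{-\alpha},|k|^{-d-1}\big).$$
The right side is integrable with respect to $S$. Near the origin this follows from $W(P)<\infty$. At infinity it follows because the finite second moment bounds the $S$-measure of all unit balls uniformly.

Finally, $\widehat{wh_\ell}\to\hat w$ away from the origin, and $S(\{0\})=0$. By the definition of $S$, extended to $wh_\ell$ by mollification, and by dominated convergence,
$$\int wh_\ell\,d\kappa=\int\widehat{wh_\ell}\,dS-w(0)\longrightarrow\int\hat w\,dS-w(0).$$
Adding the two parts gives $e_\ell(P)\to W(P)-w_0$. \qed

\end{document}
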